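\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\normB}[1]{\Big\|#1\Big\|}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Linear Extension from Arbitrary Closed Sets]{Linear Extension from Arbitrary Closed Sets for Vector-Valued Bessel Potential Spaces, with an Application to Restriction Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46E35; Secondary 31C45, 42B25, 46E40}
\keywords{Whitney extension problem, trace space, Bessel potential space, difference norm, nonlinear capacity, UMD space, $A_p$-weight}

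\begin{abstract}
We construct a bounded linear extension operator for the traces of $H^s_p(\R^d,w;X)$ on an arbitrary closed set, where $0<s\le1$, $1<p<\infty$, $w\in A_p$ and $X$ is a UMD space. For $s=1$ we also describe the traces by a difference norm. In particular, this solves the Whitney extension problem for $W^1_p(\R^d)$ in the range $1<p\le d$. The main tools are two Hardy inequalities for the nonlinear capacity of a tree. As an application we obtain linear extension operators for restriction spaces on arbitrary measurable sets.
\end{abstract}

\maketitle

\section{Introduction}

In the $L^p$-theory of evolution equations, boundary conditions are encoded in closed subspaces and quotients of vector-valued Sobolev and Bessel potential spaces. Many results pass from $\R^d$ to these subspaces and quotients once one has a bounded projection or, equivalently, a bounded linear extension operator.

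For a half-space and small smoothness, multiplication by $1_{\R^d_+}$ is such a projection. In the scalar case this is due to Shamir \cite{Sha} and Strichartz \cite{Str}, and it is a key step in Seeley's theorem on interpolation with boundary conditions \cite{See}. Meyries and Veraar \cite{MV15} treated UMD spaces $X$ and power weights. Lindemulder \cite{Lin} characterized $H^s_p(\R^d,w;X)$, for $w\in A_p$, by a randomized difference norm. He deduced that, for $s\in(0,1)$, the indicator $1_{\R^d_+}$ is a multiplier exactly when a Hardy inequality holds. Here we ask for a projection, and for a difference norm, when the half-space is replaced by an arbitrary set and no Hardy inequality is assumed.

A function $f\in H^s_p(\R^d,w;X)$ has a Lebesgue value $f^*(x)$ quasi-everywhere (q.e.), that is, outside a set of Bessel capacity zero; see Section~\ref{sec:cap}. For a closed set $K\subset\R^d$, the \emph{trace space} $H^s_p(\R^d,w;X)|_K$ consists of the functions $u=f^*|_K$, identified when they agree q.e. The norm of $u$ is the infimum of the norms of all such $f$. There are two basic questions:
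\begin{itemize}
\item[(a)] Can a nearly optimal extension $f$ be chosen to depend linearly on $u$?
\item[(b)] How can one recognize a trace, and compute its norm, from its values on $K$?
\end{itemize}

For $X=\C$, $w=1$ and $s=1$ this is the Whitney extension problem for $W^1_p(\R^d)$. For $p>d$, where all functions are continuous, it was solved by Shvartsman \cite{Sh09}, and Fefferman, Israel and Luli \cite{FIL} treated derivatives of any order. For $p=2$ orthogonal projection answers (a). Otherwise, the results for $p\le d$ require $K$ to be uniformly thick. Ahlfors regular sets were treated by Jonsson and Wallin \cite{JW} and Shvartsman \cite{Sh06}, and sets with a lower bound on the Hausdorff content at all points and scales by Vodop'yanov and Tyulenev \cite{VT}. For general compact sets the closest result is that of Tyulenev \cite{Ty}, whose extension operator loses integrability: it maps $W^1_p(\R^d)|_K$ into $W^1_{p-\epsilon}(\R^d)$.

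Our main result answers (a) without any assumption on $K$ and without loss.

\begin{thm}\label{thm:main}
Let $X$ be a UMD space, $s\in(0,1]$, $p\in(1,\infty)$ and $w\in A_p(\R^d)$. For every closed set $K\subset\R^d$ there is a linear operator
\[
E:H^s_p(\R^d,w;X)|_K\longrightarrow H^s_p(\R^d,w;X)
\]
such that $(Eu)^*=u$ q.e.\ on $K$ for all $u$. Its norm is bounded independently of $K$.
\end{thm}

As far as we know, this is new already for $W^1_p(\R^d)$ with $p\le d$ and $p\neq2$. For $p=1$ there is no linear extension operator even from a hyperplane \cite{Pee}. Our method does not cover $s>1$.

\begin{remark}
The operator $E$ is explicit and does not depend on $X$. We prove the more precise Theorem~\ref{thm:precise}, which also answers (b). For $s=1$ it gives
\begin{equation}\label{eq:intro}
\norm{u}_{W^1_p|_K}^p\eqsim\sum_{Q\in\A}\frac{w(Q)}{\ell_Q^{p}}\big(\tau_Q\delta_Q(u)\big)^p
+\sup_{n\ge0}\sum_{\ell_Q=2^{-n}}\frac{w(Q)}{\ell_Q^{p}}\big(\tau_Q\delta_Q(u)\big)^p .
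\end{equation}
Here $Q$ denotes a dyadic cube of side length $\ell_Q$, and $\delta_Q(u)$ is the difference between a mean of $u$ over $K\cap Q$ and a weighted mean of $u$ at coarser scales. The family $\A$, the means and the numbers $\tau_Q\in[0,1]$ are computed from $K$ by an explicit recursion. For $s<1$ our criterion is stated in terms of explicit approximations of $Eu$, and not as a sum like \eqref{eq:intro}. For $s=1$, Theorem~\ref{thm:main} holds for Sobolev spaces with values in any Banach space (Corollary~\ref{cor:banach}).
\end{remark}

The idea of the construction is as follows. If $K$ has small capacity in a cube $Q$, the data on $K\cap Q$ should have little influence on the extension at the scale of $Q$. We therefore go through the dyadic scales and, near $Q$, move the current approximation only a fraction $\tau_Q$ of the way towards the mean of $u$ with respect to an equilibrium measure. This fraction is comparable to the term that $Q$ contributes to the Wiener series of $K$. Errors come from finer scales, through the means, and from coarser scales, through the current approximation. Each kind is controlled by a Hardy inequality on the dyadic tree. To pass from the resulting $\ell^p$-estimates to $H^s_p$, we thin out the cubes to a sparse family without essentially changing the Wiener series.

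Several ingredients have precedents. Dyadic models for Bessel capacities go back to Hedberg and Wolff \cite{HW}; for potential theory on trees see \cite{ARSW}. Scale-by-scale corrections with Frostman-type measures are used in \cite{VT,Ty}. Fefferman and Klartag \cite{FK} used Hardy inequalities and a Markov kernel depending on $p$ to construct linear extension operators on radially symmetric trees. The trees that occur here have no symmetry.

Our application concerns restrictions in the almost everywhere sense. For a measurable set $\Omega\subset\R^d$, let $H^s_p(\Omega,w;X)$ be the space of restrictions to $\Omega$ of elements of $H^s_p(\R^d,w;X)$, with the quotient norm.

\begin{thm}\label{thm:restr}
Let $X$, $s$, $p$ and $w$ be as in Theorem~\ref{thm:main}. For every measurable set $\Omega\subset\R^d$ there is a linear extension operator from $H^s_p(\Omega,w;X)$ to $H^s_p(\R^d,w;X)$, with norm bounded independently of $\Omega$.
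\end{thm}

In the unweighted scalar case this was known under a measure density condition \cite{Sh06,HKT}. Rychkov \cite{Ry} proved it for open sets under a Hausdorff content condition and asked whether his assumptions are sharp. Theorem~\ref{thm:restr} shows that for $s\le1$ none is needed.

Section~\ref{sec:pre} collects the prerequisites. Section~\ref{sec:tree} treats capacities on the dyadic tree. In Section~\ref{sec:ext} we construct $E$ and prove the main result, and in Section~\ref{sec:appl} we prove Theorem~\ref{thm:restr}.

\textbf{Notations and conventions.} We fix $X$, $s$, $p$ and $w$ as in Theorem~\ref{thm:main} and abbreviate $H^s_p=H^s_p(\R^d,w;X)$. The norm of $L^p(\R^d,w)$ and of $L^p(\R^d,w;X)$ is written $\norm{\cdot}_{p,w}$, and the norm of $X$ is written $|\cdot|$. Implicit constants depend only on $X,d,s,p,w$. Cubes are closed and axis-parallel, $x_Q$ is the centre of $Q$, and $\lambda Q$ is its concentric dilate.

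\section{Prerequisites}\label{sec:pre}

\subsection{UMD Spaces and Function Spaces}

We refer to \cite{HNVW} for UMD spaces and $\mathcal R$-boundedness. Let $\mathcal J_s=(1-\Delta)^{s/2}$, so that $\norm{f}_{H^s_p}=\norm{\mathcal J_sf}_{p,w}$. Since $X$ is reflexive, so is $H^s_p$.

Fix $\varphi\in\mathcal S(\R^d)$ with $0\le\hat\varphi\le1$, $\hat\varphi(\xi)=1$ for $|\xi|\le1$ and $\hat\varphi(\xi)=0$ for $|\xi|\ge3/2$. For $j\ge0$ put
\[
f_j=2^{jd}\varphi(2^j\cdot)*f,\qquad f_{-1}=0,\qquad S_jf=f_j-f_{j-1}.
\]
By \cite[Section~3]{MV15}, we have $H^1_p=W^1_p(\R^d,w;X)$ and
\begin{equation}\label{eq:LP}
\norm{f}_{H^s_p}\eqsim\sup_N\Big(\mathbb E\normB{\sum_{k=0}^N\varepsilon_k2^{ks}S_kf}_{p,w}^p\Big)^{1/p},
\end{equation}
where $(\varepsilon_k)$ is a Rademacher sequence. The family $\{S_k\}$ is $\mathcal R$-bounded on $L^p(\R^d,w;X)$ \cite[Section~3]{Lin}. By \cite[Proposition~3.12]{MV12},
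\begin{equation}\label{eq:F}
\normB{\sup_k2^{ks}|S_kf|}_{p,w}\lesssim\norm{f}_{H^s_p}\lesssim\normB{\sum_k2^{ks}|S_kf|}_{p,w}.
\end{equation}

\subsection{Muckenhoupt Weights and Sparse Families}

We use three standard properties of $w\in A_p$ \cite{Gra}. It is doubling. The maximal operator $M$, taken over all cubes, is bounded on $L^p(w)$ and on $L^{p'}(w^{1-p'})$. Finally, if $U$ is a subset of a cube $B$ with $w(U)\gtrsim w(B)$, then $|U|\gtrsim|B|$.

Let $\D_j$ be the set of dyadic cubes of side length $2^{-j}$, and let $\D=\bigcup_{j\ge0}\D_j$. From now on $P,Q,R,S$ denote cubes of $\D$, and $\hat Q$ is the parent of $Q$. Note that $5Q\subset3\hat Q$. A \emph{chain} is a sequence $Q_0\supset Q_1\supset\cdots$ with $Q_j\in\D_j$. It \emph{ends} at the point $\bigcap_jQ_j$. Cubes $Q$ and $R$ are \emph{neighbours} if $5Q\cap5R\ne\emptyset$ and $1/2\le\ell_R/\ell_Q\le2$. Put
\[
\sigma_Q=\ell_Q^{-sp}w(Q),\qquad \norm{b}_\sigma=\Big(\sum_{Q\in\D}\sigma_Q|b_Q|^p\Big)^{1/p},
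\]
and let $\ell^p(\sigma)$ be the corresponding sequence space. The numbers $\sigma_S$ of the children $S$ of $Q$ add up to $2^{sp}\sigma_Q$, and $\sigma_Q\eqsim\sigma_R$ for neighbours.

A family $\mathcal F\subset\D$ is \emph{sparse} if there are measurable sets $U_Q\subset9Q$, $Q\in\mathcal F$, with bounded overlap and $w(U_Q)\gtrsim w(Q)$. Each $\D_n$ is sparse, and so is the union of two sparse families. Put $\omega_Q(x)=(1+|x-x_Q|/\ell_Q)^{-d-s}$.

\begin{lemma}\label{lem:sparse}
If $\mathcal F$ is sparse and $\lambda_Q\ge0$, then
$\norm{\sum_{Q\in\mathcal F}\ell_Q^{-s}\lambda_Q\omega_Q}_{p,w}\lesssim\norm{\lambda1_{\mathcal F}}_\sigma$.
\end{lemma}
\begin{proof}
For $0\le h\in L^{p'}(w^{1-p'})$ we have $\int\omega_Qh\lesssim|Q|\inf_{9Q}Mh\lesssim\int_{U_Q}Mh$. By duality, the left-hand side is therefore at most a constant times $\norm{\sum_{Q\in\mathcal F}\ell_Q^{-s}\lambda_Q1_{U_Q}}_{p,w}$. Now use the bounded overlap and doubling.
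\end{proof}

Given a nonzero function $0\le g\in L^p(\R^d,w)$, define
\[
G_Q=\sup\Big\{\fint_Bg:\ B\text{ a cube containing }Q\Big\},\qquad a_Q=\ell_Q^sG_Q .
\]
Then $G_Q$ is nondecreasing along chains, $G_Q\lesssim Mg$ on $9Q$, and $a_Q\eqsim a_R$ for neighbours. Let $\G$ consist of $\D_0$ and of all $Q$ with $\lfloor\log_2G_Q\rfloor\ne\lfloor\log_2G_{\hat Q}\rfloor$. Summing a geometric series gives $\sum_{Q\in\G}G_Q^p1_Q\lesssim(Mg)^p$ a.e. Hence, for every sparse family $\mathcal F$,
\begin{equation}\label{eq:a1}
\norm{a1_{\G}}_\sigma+\norm{a1_{\mathcal F}}_\sigma\lesssim\norm{g}_{p,w}.
\end{equation}
Along a chain, $G_Q$ grows by less than a factor $2$ until the next cube of $\G$ is reached. Therefore
\begin{equation}\label{eq:a2}
\sum_{i\ge j}a_{Q_i}\lesssim a_{Q_j}+\sum_{i\ge j}(a1_\G)_{Q_i}.
\end{equation}

\subsection{Capacity and Lebesgue Values}\label{sec:cap}

A set is \emph{polar}, or of Bessel capacity zero, if $\mathcal J_{-s}g=\infty$ on it for some $0\le g\in L^p(\R^d,w)$; cf.\ \cite{AH}. Polar sets are Lebesgue null, and countable unions of polar sets are polar.

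\begin{lemma}\label{lem:polar}
\begin{itemize}
\item[(i)] If $N$ is polar, there is $0\le b\in\ell^p(\sigma)$ such that $\sum_jb_{Q_j}=\infty$ for every chain ending in $N$.
\item[(ii)] If $b\in\ell^p(\sigma)$, then for q.e.\ $x$ every chain ending at $x$ satisfies $\sum_j|b_{Q_j}|<\infty$.
\item[(iii)] If $b^n\to0$ in $\ell^p(\sigma)$, there is a subsequence such that, for q.e.\ $x$, every chain ending at $x$ satisfies $\sum_j|b^n_{Q_j}|\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
The kernel $k$ of $\mathcal J_{-s}$ satisfies
\[
\sum_{j\ge0}2^{j(d-s)}1_{[-1,1]^d}(2^jz)\lesssim k(z)\lesssim\sum_{j\ge0}2^{j(d-s)}(1+2^j|z|)^{-d-1}.
\]
If a chain ends at $x$, the upper bound gives $\mathcal J_{-s}g(x)\lesssim\sum_ja_{Q_j}$. So (i) follows from \eqref{eq:a1} and \eqref{eq:a2} with $b=a1_\G$. For (ii) take $g=\sup_Q\ell_Q^{-s}|b_Q|1_Q$. Then $\norm{g}_{p,w}\le\norm{b}_\sigma$, and the lower bound gives $\mathcal J_{-s}g(x)\gtrsim\sum_j|b_{Q_j}|$. For (iii) choose a subsequence with summable norms and apply (ii) to $\sum_n|b^n|$.
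\end{proof}

To a nonzero $f\in H^s_p$ we associate $g=\sup_j2^{js}|S_jf|$ if $s<1$, and $g=\sup_j2^{j}|S_jf|+|\nabla f|$ if $s=1$, together with the corresponding $G$, $a$ and $\G$. By \eqref{eq:F}, $\norm{g}_{p,w}\lesssim\norm{f}_{H^s_p}$.

\begin{lemma}\label{lem:point}
\begin{itemize}
\item[(i)] For $Q\in\D_j$ we have $|S_jf|+\ell_Q|\nabla f_j|+\ell_Q|\nabla f_{j-1}|\lesssim a_Q$ on $5Q$.
\item[(ii)] If a chain ends at $x$ and $\sum_ja_{Q_j}<\infty$, then $x$ is a Lebesgue point of $f$, and its Lebesgue value satisfies $|f^*(x)-f_j(x)|\lesssim\sum_{i>j}a_{Q_i}$ for $j\ge-1$. This is the case for q.e.\ $x$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) If $\kappa\in\mathcal S(\R^d)$, then $2^{jd}|\kappa(2^j\cdot)|*g\lesssim G_Q$ on $5Q$. As $S_jf$ is reproduced by such a convolution, $|S_jf|+\ell_Q|\nabla S_jf|\lesssim a_Q$ on $5Q$. For $s<1$, summing over the ancestors of $Q$ gives $|\nabla f_j|+|\nabla f_{j-1}|\lesssim\sum_{i\le j}2^{i(1-s)}G_Q\lesssim a_Q/\ell_Q$. For $s=1$ use $\nabla f_j=(\nabla f)_j$ instead.

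(ii) By (i), $f_j(x)$ converges at the stated rate. Since $|f-f_j|\lesssim2^{-js}g$ a.e., we also have $\fint_{3Q_j}|f-f_j(x)|\lesssim a_{Q_j}\to0$. The last assertion follows from \eqref{eq:a1}, \eqref{eq:a2} and Lemma~\ref{lem:polar}(ii).
\end{proof}

\begin{lemma}\label{lem:weak}
Let $F_n\in H^s_p$ be continuous functions converging weakly to $F$. If $F_n\to u$ q.e.\ on $K$, then $F^*=u$ q.e.\ on $K$.
\end{lemma}
\begin{proof}
By Mazur's lemma we may pass to convex combinations of tails and assume that $F_n\to F$ in norm. Apply Lemma~\ref{lem:point}(ii) with $j=-1$, \eqref{eq:a1} and \eqref{eq:a2} to $F_n-F$. This gives $|F_n(x)-F^*(x)|\lesssim\sum_jb^n_{Q_j}$ q.e., where $\norm{b^n}_\sigma\to0$. Now use Lemma~\ref{lem:polar}(iii).
\end{proof}

\section{Capacities on the Dyadic Tree}\label{sec:tree}

In this section and the next, $K$ is a fixed closed set.

\subsection{Equilibrium Measures}

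For $Q\in\D_n$ put $c^n_Q=\sigma_Q$ if $Q$ meets $K$, and $c^n_Q=0$ otherwise. For larger cubes define $c^n_Q$ by the series and parallel laws
\begin{equation}\label{eq:rec}
(c_Q^n)^{1-p'}=\sigma_Q^{1-p'}+\Big(\sum_{\hat S=Q}c^n_S\Big)^{1-p'},
\end{equation}
where $0^{1-p'}=\infty$. By induction on the size of $Q$, the numbers $c^n_Q$ are nonincreasing in $n$. Their limits $c_Q\in[0,\sigma_Q]$ again satisfy \eqref{eq:rec}; they are the tree capacities of the sets $K\cap Q$. Put
\[
\theta_Q=(c_Q/\sigma_Q)^{1/(p-1)},\qquad \pi(S,Q)=\prod_{S\subsetneq R\subset Q}(1-\theta_R)\quad(S\subset Q).
\]
Then \eqref{eq:rec} becomes
\begin{equation}\label{eq:flow}
c_Q=\sigma_Q\theta_Q^{p-1}=(1-\theta_Q)^{p-1}\sum_{\hat S=Q}c_S .
\end{equation}
In particular $\theta_Q\le2^{sp'}(1-\theta_Q)$, so $1-\theta_Q\gtrsim1$. Moreover, $c_Q=0$ if and only if $c_S=0$ for all children $S$ of $Q$.

Let $c_Q>0$. By \eqref{eq:flow}, there is a random chain through $Q$ that passes through $S\subset Q$ with probability
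\[
m_Q(S)=c_S\,\pi(S,Q)^{p-1}/c_Q .
\]
Almost surely all its cubes meet $K$. As $K$ is closed, the distribution $\nu_Q$ of its end point is a probability measure on $K\cap Q$.

For $\alpha>0$ and $\theta\in[0,1]$ we have $1-(1-\theta)^\alpha\ge\min(\alpha,1)\theta$. Telescoping therefore gives, for every chain and every $j$,
\begin{equation}\label{eq:tel}
\sum_{i\ge j}\theta_{Q_i}\pi(Q_i,Q_j)^\alpha\lesssim_\alpha1,\qquad
\sum_{i\le j}\theta_{Q_i}\pi(Q_j,Q_i)^\alpha\lesssim_\alpha1 .
\end{equation}
Taking the expectation of the first inequality, with $\alpha=1/2$, yields
\begin{equation}\label{eq:energy}
\sum_{S\subset Q}\sigma_S\theta_S^p\,\pi(S,Q)^{p-1/2}\lesssim c_Q .
\end{equation}

The next lemma is the Kellogg property of \cite{HW} in the present setting.

\begin{lemma}\label{lem:kellogg}
For q.e.\ $x\in K$, every chain ending at $x$ satisfies $\lim_j\pi(Q_j,Q_i)=0$ for all $i$.
\end{lemma}
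\begin{proof}
Fix $Q\in\D_0$, and form $\theta^n$ and $\pi^n$ from $c^n$. Put $b^n_S=\theta^n_S\pi^n(S,Q)$ for $S\subset Q$ with $\ell_S\ge2^{-n}$, and $b^n_S=0$ otherwise. We have $\theta^n_S=1$ if $S\in\D_n$ meets $K$. So $b^n$ sums to $1$ along every chain that starts at $Q$ and ends in $K$. The proof of \eqref{eq:energy}, with $\alpha=1$, gives $\norm{b^n}_\sigma^p\le c^n_Q\le\sigma_Q$. Hence $b^n$ converges weakly to its coordinatewise limit $b_S=\theta_S\pi(S,Q)1_{S\subset Q}$.

By Mazur's lemma and Lemma~\ref{lem:polar}(iii), $b$ also sums to $1$ along such chains, except when the end point lies in a polar set. This sum equals $1-\lim_j\pi(Q_j,Q)$. Since $\pi(Q_i,Q)>0$, the lemma follows.
\end{proof}

\subsection{Two Hardy Inequalities}

For $b\ge0$ define
\[
(\mathcal Hb)_Q=\theta_Q\sum_{S\subset Q}m_Q(S)b_S,\qquad
(\mathcal H'b)_Q=\theta_Q\sum_{R\supset Q}\pi(Q,R)b_R,
\]
both being $0$ if $c_Q=0$.

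\begin{prop}\label{prop:hardy}
We have $\norm{\mathcal Hb}_\sigma+\norm{\mathcal H'b}_\sigma\lesssim_p\norm{b}_\sigma$.
\end{prop}
\begin{proof}
Let $c_Q>0$ and write $\pi=\pi(S,Q)$. By H\"older's inequality and \eqref{eq:energy},
\[
\Big(\sum_{S\subset Q}\sigma_S\theta_S^{p-1}\pi^{p-1}b_S\Big)^p
\le\Big(\sum_{S\subset Q}\sigma_S\theta_S^p\pi^{p-\frac12}\Big)^{p-1}\sum_{S\subset Q}\sigma_Sb_S^p\pi^{\frac{p-1}2}
\lesssim c_Q^{p-1}\sum_{S\subset Q}\sigma_Sb_S^p\pi^{\frac{p-1}2}.
\]
As $\sigma_Q\theta_Q^p=\theta_Qc_Q$, it follows that
\[
\sigma_Q(\mathcal Hb)_Q^p\lesssim\theta_Q\sum_{S\subset Q}\sigma_Sb_S^p\,\pi(S,Q)^{\frac{p-1}2}.
\]
Summing over $Q$ and using the second inequality in \eqref{eq:tel} proves the bound for $\mathcal H$.

If $c_Q>0$, then $\theta_R>0$ for all $R\supset Q$. H\"older's inequality and the second inequality in \eqref{eq:tel}, with $\alpha=1/(2(p-1))$, give
\[
\Big(\sum_{R\supset Q}\pi(Q,R)b_R\Big)^p\lesssim\sum_{R\supset Q}\theta_R^{1-p}\pi(Q,R)^{p-\frac12}b_R^p .
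\]
Multiply by $\sigma_Q\theta_Q^p$ and sum over $Q$. By \eqref{eq:energy}, the coefficient of $b_R^p$ is at most a constant times $\theta_R^{1-p}c_R=\sigma_R$.
\end{proof}

By Lemma~\ref{lem:polar}(i), the bound for $\mathcal H$ shows that \emph{every $\nu_Q$ vanishes on polar sets}.

\subsection{Selection of a Sparse Family}

Fix $\eta>0$ with $2\eta\le1-2^{-s}$ and $(1-\eta)^p\ge2^{-s/2}$. Call $Q$ \emph{thick} if $\theta_Q\ge\eta$ and \emph{thin} otherwise. By the choice of $\eta$,
\begin{equation}\label{eq:thin}
\pi(Q,P)^p\ge(\ell_Q/\ell_P)^{s/2}\quad\text{if all $R$ with $Q\subsetneq R\subset P$ are thin.}
\end{equation}
We single out two classes of cubes.
\begin{itemize}
\item A thin cube $Q$ is \emph{principal} if it has no thin parent, or if $\theta_Q>(\ell_Q/\ell_P)^s\theta_P$, where $P$ is the smallest principal cube strictly containing $Q$. This definition is recursive, from large cubes to small ones.
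\item A thick cube $Q$ is a \emph{border cube} if $5Q$ meets a thin cube $S$ with $1/2\le\ell_S/\ell_Q\le2$.
\end{itemize}
Let $\A$ be the family of all principal cubes and all border cubes, and put
\[
\tau_Q=\begin{cases}1&\text{if $Q$ is thick},\\ \theta_Q/\eta&\text{if $Q$ is principal},\\ 0&\text{otherwise}.\end{cases}
\]
Thus $\tau_Q\le\min(1,\theta_Q/\eta)$.

\begin{prop}\label{prop:select}
\begin{itemize}
\item[(i)] For $Q\subsetneq R$ we have
$k(Q,R):=\prod_{Q\subsetneq S\subsetneq R}(1-\tau_S)\lesssim\pi(Q,R)$.
\item[(ii)] The family $\A$ is sparse.
\end{itemize}
\end{prop}
\begin{proof}
(i) We may assume that all $S$ in the product are thin. Group them according to the smallest principal cube $P\supset S$. Within a group, $\theta_S\le(\ell_S/\ell_P)^s\theta_P$. Since $1-\theta\ge e^{-2\theta}$ for $\theta\le1/2$, the product of the numbers $1-\theta_S$ over the group is at least
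\[
\exp\Big(-\frac{2\theta_P}{1-2^{-s}}\Big)\ge e^{-\theta_P/\eta}\ge\max(1-\tau_P,e^{-1}).
\]
For all groups but at most one, $P$ itself occurs in the product. Together with $1-\theta_R\gtrsim1$, this proves (i).

(ii) Let $P$ be thin. Consider non-overlapping cubes $Q\subsetneq P$, each satisfying the hypothesis of \eqref{eq:thin}. By \eqref{eq:flow}, $\sum_Qc_Q\pi(Q,P)^{p-1}\le c_P$. Hence
\begin{equation}\label{eq:pack}
\sum_Q(\ell_P/\ell_Q)^{s(p-\frac12)}\theta_Q^{p-1}w(Q)\le\theta_P^{p-1}w(P).
\end{equation}

\emph{Principal cubes.} Let $P$ be principal, and apply \eqref{eq:pack} to the maximal cubes $Q\subsetneq P$ with $\theta_Q>(\ell_Q/\ell_P)^s\theta_P$. (There are none if $\theta_P=0$.) We get $\sum_Qw(Q)\le2^{-s/2}w(P)$. Every principal cube strictly inside $P$ lies in one of these cubes. So the sets $U_P=P\setminus\bigcup Q$ are disjoint up to null sets, and $w(U_P)\gtrsim w(P)$.

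\emph{Border cubes.} Two further consequences of \eqref{eq:pack} hold for any thin $P$. It has a child $P'$ with $\theta_{P'}\le2^{-s}\theta_P$, and its maximal thick subcubes have total $w$-measure at most $(\theta_P/\eta)^{p-1}w(P)$.

Let $Q$ be a border cube, and let $S\subset9Q$ be a thin cube as in the definition. Descending $n$ generations from $S$, we find $S'\subset S$ with $\theta_{S'}\le2^{-ns}\eta$. Put
\[
U_Q=\tfrac12S'\setminus\bigcup\{9R:\ R\subset S'\text{ thick}\}.
\]
By doubling, the union has $w$-measure $\lesssim2^{-ns(p-1)}w(S')$. So we can fix $n$, depending only on $d,s,p,w$, such that $w(U_Q)\ge\frac12w(\frac12S')\gtrsim w(Q)$.

Suppose that $x\in U_Q\cap U_R$ for another border cube $R$. Then $R$ is thick and $x\in9R\cap\frac12S'$. If $\ell_R<\ell_{S'}/20$, this forces $R\subset S'$, which contradicts $x\in U_Q$. Thus $\ell_R\gtrsim\ell_Q$, and by symmetry $\ell_R\eqsim\ell_Q$. Hence the sets $U_Q$ have bounded overlap.
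\end{proof}

\section{The Extension Operator}\label{sec:ext}

\subsection{Notation}

Choose smooth functions $\chi_Q$ with $1_{3Q}\le\chi_Q\le1_{5Q}$ and $|\nabla\chi_Q|\lesssim\ell_Q^{-1}$. Enumerate each $\D_j$, and for $Q\in\D_j$ put
\[
\psi_Q=\tau_Q\chi_Q\prod_{R\in\D_j\text{ before }Q}(1-\tau_R\chi_R),\qquad
\rho_j=\sum_{Q\in\D_j}\psi_Q=1-\prod_{Q\in\D_j}(1-\tau_Q\chi_Q).
\]
All sums and products here are locally finite. We have
\begin{equation}\label{eq:psi}
\psi_Q+\ell_Q|\nabla\psi_Q|\lesssim\tau_Q1_{5Q},\qquad 0\le1-\rho_j\le1-\tau_Q\ \text{ on }3Q .
\end{equation}

Call $u:K\to X$ \emph{admissible} if it is Bochner integrable with respect to every $\nu_Q$. For such $u$ put $u_Q=\int u\,d\nu_Q$, and $u_Q=0$ if $c_Q=0$. Define smooth functions $E_ju$ by $E_{-1}u=0$ and
\begin{equation}\label{eq:E}
E_ju=E_{j-1}u+\sum_{Q\in\D_j}\psi_Q\,(u_Q-E_{j-1}u).
\end{equation}
They depend linearly on $u$ and are unchanged if $u$ is modified on a polar set. The \emph{differences} and the \emph{difference norm} of $u$ are
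\[
\delta_Q(u)=\sup_{5Q}|u_Q-E_{j-1}u|\quad(Q\in\D_j),\qquad
[u]=\sup_{n\ge0}\norm{\tau\delta(u)1_{\A\cup\D_n}}_\sigma .
\]
For $s=1$, $[u]^p$ is comparable to the right-hand side of \eqref{eq:intro}.

\subsection{Statement of the Main Result}

The following theorem contains Theorem~\ref{thm:main}.

\begin{thm}\label{thm:precise}
A function $u:K\to X$ belongs to $H^s_p|_K$ if and only if it is admissible, $E_nu\to u$ q.e.\ on $K$, and $\sup_n\norm{E_nu}_{H^s_p}<\infty$. In that case $E_nu$ converges in $L^p(\R^d,w;X)$, and weakly in $H^s_p$, to a function $Eu$ with trace $u$, and
\[
\norm{u}_{H^s_p|_K}\eqsim\norm{Eu}_{H^s_p}\eqsim\sup_n\norm{E_nu}_{H^s_p}.
\]
If $s=1$, then $\sup_n\norm{E_nu}_{H^s_p}$ may be replaced by $[u]$ throughout.
\end{thm}

\subsection{Proof of the Main Result}

Fix a nonzero $f\in H^s_p$, with $a$ and $\G$ as in Section~\ref{sec:cap}, and let $u=f^*|_K$. Put
\[
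r_j=E_ju-f_j,\qquad e_Q=\sup_{5Q}|r_{j-1}|\quad(Q\in\D_j).
\]
We call a nonnegative sequence $\lambda$ \emph{controlled} if $\lambda\lesssim a+h$ for some $h\ge0$ with $\norm{h}_\sigma\lesssim\norm{f}_{H^s_p}$. If $\lambda$ is controlled, so is the sequence obtained by summing $\lambda$ over the neighbours of each cube. By \eqref{eq:a1} and Proposition~\ref{prop:select}(ii),
\begin{equation}\label{eq:contr}
\sup_n\norm{\lambda1_{\A\cup\D_n}}_\sigma\lesssim\norm{f}_{H^s_p}\qquad\text{for controlled }\lambda .
\end{equation}

\begin{lemma}\label{lem:key}
The function $u$ is admissible, the sequences $\tau e$ and $\tau\delta(u)$ are controlled, and $E_nu\to u$ q.e.\ on $K$. In particular, $[u]\lesssim\norm{f}_{H^s_p}$.
\end{lemma}
\begin{proof}
Put $b=a1_{\G\cup\A}$. By \eqref{eq:a1}, $\norm{b}_\sigma\lesssim\norm{f}_{H^s_p}$.

\textbf{Step I.} \emph{Errors from finer scales.}
Let $Q\in\D_j$ with $c_Q>0$. By Lemma~\ref{lem:point} and \eqref{eq:a2},
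\[
\sup_{y\in5Q}\int|u-f_j(y)|\,d\nu_Q\lesssim\sum_{S\subset Q}m_Q(S)a_S\lesssim a_Q+\sum_{S\subset Q}m_Q(S)b_S .
\]
By Proposition~\ref{prop:hardy} the right-hand side is finite, so $u$ is admissible. Moreover, $B_Q:=\sup_{5Q}|u_Q-f_j|$ satisfies $\tau B\lesssim a+\mathcal Hb$. Thus $\tau B$ is controlled.

\textbf{Step II.} \emph{Errors from coarser scales.}
By \eqref{eq:E},
\[
r_j=(1-\rho_j)(r_{j-1}-S_jf)+\sum_{R\in\D_j}\psi_R(u_R-f_j).
\]
Let $Q\in\D_{j+1}$ and evaluate this identity on $5Q\subset3\hat Q$. By \eqref{eq:psi}, Lemma~\ref{lem:point}(i) and Step~I,
\[
e_Q\le(1-\tau_{\hat Q})e_{\hat Q}+C(a_{\hat Q}+h_{\hat Q}),
\]
where $\norm{h}_\sigma\lesssim\norm{f}_{H^s_p}$. Since $e=0$ on $\D_0$, iteration gives
\begin{equation}\label{eq:e}
e_Q\lesssim\sum_{R\supsetneq Q}k(Q,R)(a_R+h_R).
\end{equation}
By Proposition~\ref{prop:select}(i), the terms with $h$ contribute at most $C(\mathcal H'h)_Q$ to $\tau_Qe_Q$. For the terms with $a$ we claim that
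\begin{equation}\label{eq:claim}
\sum_{R\supsetneq Q}k(Q,R)a_R\lesssim a_Q+\sum_{R\supset Q}\pi(Q,R)b_R .
\end{equation}

If $\hat Q$ is thick, only the term $a_{\hat Q}\lesssim a_Q$ is nonzero. Otherwise, let $P$ be the largest cube such that all $R$ with $\hat Q\subset R\subset P$ are thin. Then $P$ is principal. Only these cubes $R$, and $\hat P$ if it exists, contribute to the sum. The term of $\hat P$ is at most $C\pi(Q,P)a_P=C\pi(Q,P)b_P$.

For $\hat Q\subset R\subset P$, let $R^*\subset P$ be the smallest cube of $\G\cup\A$ containing $R$. Then $G_R\le2G_{R^*}$, so \eqref{eq:thin} gives
\[
\pi(Q,R)a_R=\frac{\pi(Q,R^*)}{\pi(R,R^*)}\,a_R\le2(\ell_R/\ell_{R^*})^{s/2}\,\pi(Q,R^*)\,b_{R^*}.
\]
Summing a geometric series for each $R^*$ proves \eqref{eq:claim}.

We conclude that $\tau e\lesssim a+\mathcal H'(b+h)$, which is controlled by Proposition~\ref{prop:hardy}. Since
\[
u_Q-E_{j-1}u=(u_Q-f_j)+S_jf-r_{j-1},
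\]
we have $\delta(u)\lesssim B+a+e$. So $\tau\delta(u)$ is controlled too, and \eqref{eq:contr} gives the bound for $[u]$.

\textbf{Step III.} \emph{Convergence on $K$.}
For q.e.\ $x\in K$, a chain ending at $x$ satisfies $\sum_i(a_{Q_i}+h_{Q_i})<\infty$ and the conclusion of Lemma~\ref{lem:kellogg}. By \eqref{eq:e}, Proposition~\ref{prop:select}(i) and dominated convergence,
\[
|r_{j-1}(x)|\le e_{Q_j}\lesssim\sum_{i<j}\pi(Q_j,Q_i)(a_{Q_i}+h_{Q_i})\longrightarrow0 .
\]
As $f_j(x)\to u(x)$, the proof is complete.
\end{proof}

The next lemma concerns an arbitrary admissible function.

\begin{lemma}\label{lem:one}
Let $v$ be admissible with $[v]<\infty$. Then $E_nv$ converges in $L^p(\R^d,w;X)$. If $s=1$, then $\sup_n\norm{E_nv}_{W^1_p(\R^d,w;X)}\lesssim[v]$.
\end{lemma}
\begin{proof}
By \eqref{eq:E} and \eqref{eq:psi}, $\norm{E_jv-E_{j-1}v}_{p,w}\lesssim2^{-js}[v]$. This gives the convergence and the bound $\norm{E_nv}_{p,w}\lesssim[v]$. Differentiating \eqref{eq:E}, we get
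\[
\nabla E_jv=(1-\rho_j)\nabla E_{j-1}v+\sum_{Q\in\D_j}\nabla\psi_Q\,(v_Q-E_{j-1}v),
\]
and hence
\begin{equation}\label{eq:grad}
|\nabla E_nv|\lesssim\sum_{j\le n}\sum_{Q\in\D_j}\ell_Q^{-1}\tau_Q\delta_Q(v)1_{5Q}\prod_{j<i\le n}(1-\rho_i).
\end{equation}
If $Q\in\D_j\setminus\A$ is thin, then $\tau_Q=0$. If it is thick, all cubes of $\D_{j+1}$ meeting $5Q$ are thick, so $\rho_{j+1}=1$ on $5Q$. Thus only cubes of $\A\cup\D_n$ contribute to \eqref{eq:grad}. For $s=1$, Lemma~\ref{lem:sparse} now gives $\norm{\nabla E_nv}_{p,w}\lesssim[v]$.
\end{proof}

For $s<1$ the norm is not local, and the region covered by thick cubes requires a paraproduct estimate.

\begin{lemma}\label{lem:para}
Let $s<1$, and let $\zeta_j$ be scalar functions with $|\zeta_j|+2^{-j}|\nabla\zeta_j|\lesssim1$. Then $\sup_n\norm{\sum_{j\le n}\zeta_jS_jf}_{H^s_p}\lesssim\norm{f}_{H^s_p}$.
\end{lemma}
\begin{proof}
Set $\zeta_j=0$ for $j>n$. Write $\zeta_j=\sum_{m\ge0}\zeta_{j,m}$, where $\zeta_{j,0}=\sum_{i\le j}S_i\zeta_j$ and $\zeta_{j,m}=S_{j+m}\zeta_j$ for $m\ge1$. Then $\norm{\zeta_{j,m}}_\infty\lesssim2^{-m}$. By Fourier support, $S_k(\zeta_{j,m}S_jf)=0$ unless $l:=j-k\ge-m-3$.

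Fix $l$ and $m$, and omit terms with $k+l<0$. The $\mathcal R$-boundedness of $\{S_k\}$, the contraction principle and \eqref{eq:LP} give
\[
\Big(\mathbb E\normB{\sum_{k\le N}\varepsilon_k2^{ks}S_k(\zeta_{k+l,m}S_{k+l}f)}_{p,w}^p\Big)^{1/p}\lesssim2^{-m}2^{-ls}\norm{f}_{H^s_p}.
\]
Since $0<s<1$, this is summable over $l\ge-m-3$ and $m\ge0$. Apply \eqref{eq:LP} once more.
\end{proof}

\begin{lemma}\label{lem:frac}
If $s<1$, then $\sup_n\norm{E_nu}_{H^s_p}\lesssim\norm{f}_{H^s_p}$.
\end{lemma}
\begin{proof}
\textbf{Step I.} \emph{Gradient bounds.}
If $\lambda$ is controlled, so is $(T\lambda)_Q=\sum_{R\supset Q}(\ell_Q/\ell_R)\lambda_R$. Indeed, $Ta\lesssim a$ because $G$ is nondecreasing along chains and $s<1$, and $\norm{Th}_\sigma\le\sum_{m\ge0}2^{-m(1-s)}\norm{h}_\sigma$. By \eqref{eq:grad} and Lemma~\ref{lem:key}, the sequence
\[
\ell_Q\sup_{5Q}\big(|\nabla E_{j-1}u|+|\nabla E_ju|\big),\qquad Q\in\D_j,
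\]
is therefore controlled. Also $r_j-r_{j-1}=(E_ju-E_{j-1}u)-S_jf$. So Lemmas~\ref{lem:point}(i) and~\ref{lem:key} provide a controlled sequence $\lambda$ such that, for $Q\in\D_j$,
\[
\tau_Q\delta_Q(u)+\ell_Q\sup_{5Q}|\nabla E_{j-1}u|+\tau_Q\max_{i\in\{j-1,j\}}\sup_{5Q}\big(|r_i|+\ell_Q|\nabla r_i|\big)\le\lambda_Q .
\]

\textbf{Step II.} \emph{Decomposition.}
Put $\zeta_j=1-\prod(1-\chi_Q)$, where the product is over the thick cubes of $\D_j$, and put $\zeta_{-1}=0$. Define
\[
v_j=(1-\zeta_j)(E_ju-E_{j-1}u)+(\zeta_{j-1}-\zeta_j)r_{j-1}.
\]
Then $E_ju-E_{j-1}u=\zeta_jS_jf+v_j+\zeta_jr_j-\zeta_{j-1}r_{j-1}$, so
\begin{equation}\label{eq:dec}
E_nu=\sum_{j\le n}\zeta_jS_jf+\sum_{j\le n}v_j+\zeta_nr_n .
\end{equation}
The first sum is bounded by Lemma~\ref{lem:para}. We claim that
\begin{equation}\label{eq:v}
|v_j|+2^{-j}|\nabla v_j|\lesssim\sum_{Q\in\A\cap(\D_{j-1}\cup\D_j)}\lambda_Q1_{5Q},\qquad
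|\zeta_nr_n|+2^{-n}|\nabla(\zeta_nr_n)|\lesssim\sum_{Q\in\D_n}\lambda_Q1_{5Q},
\end{equation}
where $\D_{-1}=\emptyset$. The second estimate holds because $\zeta_n$ is supported in the sets $5Q$ with $Q$ thick, and $\tau_Q=1$ for these cubes.

For the first estimate, note that $(1-\zeta_j)\psi_Q=0$ for $Q\in\D_j\setminus\A$: either $\tau_Q=0$, or $\zeta_j=1$ on $5Q$. By \eqref{eq:E} and \eqref{eq:psi}, this takes care of the first term of $v_j$. The second term vanishes for $j=0$. Suppose that $j\ge1$ and $\zeta_{j-1}(x)\ne\zeta_j(x)$. These values are not both $1$, so $x$ lies in a thin cube of $\D_{j-1}\cup\D_j$. They are not both $0$, so $x\in5Q$ for a thick cube $Q\in\D_{j-1}\cup\D_j$. This $Q$ is a border cube, and Step~I proves the claim.

\textbf{Step III.} \emph{Summation.}
Let $v$ be smooth with $|v|+2^{-j}|\nabla v|\lesssim\sum_Q\lambda_Q1_{5Q}$, where the sum is over some cubes with $\ell_Q\eqsim2^{-j}$. Using the bound for $v$ when $k\le j$ and the bound for $\nabla v$ when $k>j$, we get
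\[
|S_kv(x)|\lesssim\sum_Q\lambda_Q\cdot
\begin{cases}2^{(k-j)d}(1+2^k|x-x_Q|)^{-d-2},&k\le j,\\ 2^{j-k}\omega_Q(x),&k>j.\end{cases}
\]
Since $0<s<1$, it follows that $\sum_k2^{ks}|S_kv|\lesssim\sum_Q\ell_Q^{-s}\lambda_Q\omega_Q$. Apply this to the functions in \eqref{eq:v}. By \eqref{eq:F}, Lemma~\ref{lem:sparse} and \eqref{eq:contr},
\[
\normB{\sum_{j\le n}v_j+\zeta_nr_n}_{H^s_p}\lesssim\normB{\sum_{Q\in\A\cup\D_n}\ell_Q^{-s}\lambda_Q\omega_Q}_{p,w}\lesssim\norm{f}_{H^s_p}.
\]
In view of \eqref{eq:dec}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
Let $u\in H^s_p|_K$. We apply Lemmas~\ref{lem:key}, \ref{lem:one} and~\ref{lem:frac} and take the infimum over all $f$ with trace $u$. They show that $u$ is admissible, that $E_nu\to u$ q.e.\ on $K$, and that
\[
[u]+\sup_n\norm{E_nu}_{H^s_p}\lesssim\norm{u}_{H^s_p|_K}.
\]
Moreover, $E_nu$ converges in $L^p(\R^d,w;X)$ to a limit $Eu$, which is linear in $u$. As $H^s_p$ is reflexive, $E_nu\to Eu$ weakly in $H^s_p$. By Lemma~\ref{lem:weak}, $Eu$ has trace $u$. Hence
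\[
\norm{u}_{H^s_p|_K}\le\norm{Eu}_{H^s_p}\le\sup_n\norm{E_nu}_{H^s_p}.
\]

Conversely, let $u$ be admissible with $E_nu\to u$ q.e.\ on $K$, and suppose that $(E_nu)$ is bounded in $H^s_p$. A subsequence converges weakly, and its limit has trace $u$ by Lemma~\ref{lem:weak}. For $s=1$, Lemma~\ref{lem:one} gives $\sup_n\norm{E_nu}_{H^1_p}\lesssim[u]$, which proves the last assertion.
\end{proof}

\subsection{The Special Case $s=1$}

\begin{cor}\label{cor:banach}
For every Banach space $Y$, the operator $E$ is a bounded linear extension operator from $W^1_p(\R^d,w;Y)|_K$ to $W^1_p(\R^d,w;Y)$. Its norm is bounded independently of $K$ and $Y$.
\end{cor}
\begin{proof}
For $f\in W^1_p(\R^d,w;Y)$, the function $g$ of Section~\ref{sec:cap} satisfies $g\lesssim M(|f|+|\nabla f|)$ a.e. Therefore Lemmas~\ref{lem:point}, \ref{lem:key} and~\ref{lem:one} hold for $Y$, with the Sobolev norm and with constants independent of $Y$. So $Tf=\lim_nE_n(f^*|_K)$ defines a bounded operator into $L^p(\R^d,w;Y)$ that depends only on the trace of $f$.

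If $f$ takes values in a finite-dimensional subspace, weak compactness gives $\norm{Tf}_{W^1_p}\lesssim\norm{f}_{W^1_p}$. Such functions are dense, so this bound holds for all $f$. Finally, $f$ and $Tf$ take values in a separable subspace. Applying the scalar case to a countable family of functionals that separates its points gives $(Tf)^*=f^*$ q.e.\ on $K$.
\end{proof}

\section{Restriction Spaces and Boundary Conditions}\label{sec:appl}

\subsection{Proof of Theorem~\ref{thm:restr}}

Choose compact sets $K_1\subset K_2\subset\cdots\subset\Omega$ that consist of density points of $\Omega$ and exhaust $\Omega$ up to a null set. Let $T_nf$ be the extension of $f^*|_{K_n}$ given by Theorem~\ref{thm:main}. The operators $T_n$ are uniformly bounded on the reflexive space $H^s_p$. So they have a cluster point $T$ in the weak operator topology, with the same bound.

Suppose that $f=0$ a.e.\ on $\Omega$. Then $f^*=0$ at every Lebesgue point of $f$ that is a density point of $\Omega$. Hence $T_nf=0$ for all $n$, and $Tf=0$. Thus $T$ induces a bounded linear operator from $H^s_p(\Omega,w;X)$ to $H^s_p$.

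For arbitrary $f$ and $n\ge m$ we have $T_nf=f$ a.e.\ on $K_m$, because polar sets are null. This condition is weakly closed, so $Tf=f$ a.e.\ on every $K_m$, and hence on $\Omega$. \qed

\subsection{Functions with Vanishing Trace}

We return to the projections with which we began.

\begin{cor}
Let $\Omega\subset\R^d$ be open. Then
\[
\{f\in H^s_p(\R^d,w;X):\ f^*=0\text{ q.e.\ on }\R^d\setminus\Omega\}
\]
is complemented in $H^s_p(\R^d,w;X)$, by a projection whose norm is bounded independently of $\Omega$. In particular, for $1<p<\infty$, the closure of $C_c^\infty(\Omega)$ in $W^1_p(\R^d)$ is complemented.
\end{cor}
\begin{proof}
With $K=\R^d\setminus\Omega$, take the projection $f\mapsto f-E(f^*|_K)$. For $X=\C$, $w=1$ and $s=1$, its range is the closure of $C^\infty_c(\Omega)$ by the theorem of Havin and Bagby \cite[Theorem~9.1.3]{AH}.
\end{proof}

\end{document}
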